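\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\End}{{\rm End}}
\numberwithin{equation}{section}

\begin{document}
\title{Decompositions of Jacobians and unimodular lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Can a power $E^{g}$, $g\geq 2$, of a complex elliptic curve be the Jacobian of a curve?
We prove that this never happens unless $E$ has complex multiplication.
We also bound the genus of a curve whose Jacobian is a quotient of such a power
by a subgroup of given exponent, uniformly in $E$.
\footnote[0]{Keywords : Jacobian, elliptic curve, unimodular lattice, successive minima.}
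\footnote[0]{MSC 2020 : 14H40, 14H42, 14K02, 11H55.}
\end{abstract}

\section{Introduction and main results}

In what follows, a {\it curve\/} is smooth, projective and connected,
and the ground field is $\C$ unless another is named.

A product of elliptic curves usually carries many principal polarizations,
and one wants to know whether any of them comes from a curve.
In dimension two this problem goes back to Hayashida and Nishi \cite{H-N}.
Like the number of decompositions of an Abelian surface, computed by Ma \cite{Ma},
it is governed by the arithmetic of quadratic forms (see Kani \cite{Ka}).
The first case of the answer is that $E\times E$ is not a Jacobian if $E$ has no complex multiplication.
For such $E$, Lange \cite{La} identified the principal polarizations of $E^{g}$
with the positive-definite unimodular lattices of rank $g$.
For $g\leq 7$ there is only the product polarization, so $E^{g}$ is not a Jacobian.
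This argument stops at $g=8$, and for $g=32$ there are already more than $8\cdot 10^{7}$ lattices to exclude.

The problem is part of the question of Ekedahl and Serre \cite{E-S} :
is the genus of a curve bounded if its Jacobian is isogenous to a product of elliptic curves?
The largest known example has genus $1777$ \cite{Au}.
Lu and Zuo \cite{L-Z} proved, for each fixed $g>11$, that only finitely many Jacobians
admit an isogeny of bounded degree to the $g$-th power of an elliptic curve.
Chen, Lu and Zuo \cite{C-L-Z}, following Kukulies' work on families \cite{Ku},
obtained bounds for the genus under arithmetic hypotheses, and these bounds depend on the field of definition.

Our aim is to settle the case of self-products without complex multiplication in every dimension,
and to give genus bounds which involve no field of definition.

\begin{theorem}\label{main1}
Let $E$ be an elliptic curve without complex multiplication and let $g\geq 2$.
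Then $E^{g}$ is not isomorphic, as an unpolarized Abelian variety, to the Jacobian of a curve.
\end{theorem}

The hypothesis on $E$ is necessary :
the Jacobians of the Bolza curve and of the Klein quartic are a square and a cube of elliptic curves.
Nor can isomorphism be replaced by isogeny, as Bring's curve of genus $4$ shows.
The theorem has the following consequences.

\begin{corollary}\label{cor1}
Let $g\geq 2$.

$(1)$
If $S$ is a positive-definite symmetric integral $g\times g$ matrix of determinant $1$ and ${\rm Im}\,\tau>0$,
then $\tau S$ is not a period matrix of a curve.

$(2)$
Let $E$ be an elliptic curve over a number field $k$ with $\End(E_{\bar k})=\Z$.
Assume that the Galois module $E[\ell]$ is absolutely irreducible for every prime $\ell$.
Then $E^{g}$ is not $k$-isogenous to the Jacobian of a curve over $k$.
\end{corollary}

The assumption in $(2)$ holds for almost all elliptic curves over $k$ (\cite{Du}, \cite{Zy}).
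Our second theorem allows isogenies, several factors, and factors of higher dimension.
The letter $c$ always denotes a positive absolute constant, which may change from one occurrence to the next.

\begin{theorem}\label{main2}
Let $a, D, N\geq 1$ be integers.
Let $A_{1},\dots ,A_{s}$ be pairwise non-isogenous principally polarized Abelian varieties of dimension at most $a$.
Assume that each $A_{j}$ either satisfies $\End(A_{j})=\Z$,
or is an elliptic curve with complex multiplication and $|{\rm disc}\,\End(A_{j})|\leq D$.
If a curve $C$ of genus $g$ admits an isogeny
\begin{equation*}
A_{1}^{r_{1}}\times \cdots \times A_{s}^{r_{s}}\longrightarrow J(C)
\end{equation*}
whose kernel is killed by $N$, then
\begin{equation*}
g\leq c\,X(\log 2X)^{2}, \qquad X=D\,a^{4}N^{4}.
\end{equation*}
\end{theorem}

Three special cases are the following.

$(1)$
If $E$ has no complex multiplication and $J(C)$ is a quotient of $E^{g}$ by a subgroup killed by $N$,
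then $g\leq cN^{4}(\log 2N)^{2}$.
This applies when $J(C)\simeq E_{1}\times\cdots\times E_{g}$ and there are isogenies $E\to E_{i}$ of degrees dividing $N$.

$(2)$
If $E$ has complex multiplication of discriminant $-D$ and $E^{g}$ is a Jacobian, then $g\leq cD(\log D)^{2}$.

$(3)$
If $A$ is principally polarized of dimension $a$, $\End(A)=\Z$, and $A^{n}$ is a Jacobian,
then $n\leq ca^{3}(\log 2a)^{2}$.

We do not remove the dependence on $N$ and $D$, so the question of Ekedahl and Serre remains open in general.

Both theorems use the metric geometry of period lattices.
Write $m_{1}\leq\cdots\leq m_{2g}$ for the squares of the successive minima of the period lattice of $J(C)$.
Buser and Sarnak \cite{B-S} proved that $m_{1}\leq c\log g$, and that the order $\log g$ is attained.
Balacheff, Parlier and Sabourau \cite{B-P-S} obtained a bound of the same order for $m_{[\lambda g]}$, for each fixed $\lambda<1$.
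The last $g$ minima are unbounded as $C$ varies in a fixed genus.
Nevertheless the bound holds for the geometric mean of all the minima, and this makes Theorem \ref{main2} uniform in the $A_{j}$.

\begin{theorem}\label{main3}
For every curve of genus $g\geq 2$ one has $m_{1}m_{2}\cdots m_{2g}\leq (c\log g)^{2g}$.
\end{theorem}

The plan is the following.
In Sect.\ref{sec:j} we show that a counterexample to Theorem \ref{main1} would make $j(E)$ an algebraic unit.
A Galois conjugate of $E$ is then far from the cusp.
In Sect.\ref{sec:self} we deduce that the curve has two maps to $E$ whose degrees are too small for its genus.
Theorem \ref{main2} is derived from Theorem \ref{main3} in Sect.\ref{sec:isog}.
Theorem \ref{main3} is proved in Sect.\ref{sec:minima}, which depends only on the conventions.

\section{Conventions}

A {\it lattice\/} is a free $\Z$-module of finite rank with a positive-definite real form $(\, ,\, )$, and $|x|^{2}=(x,x)$.
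It is {\it unimodular\/} if the form is integral of determinant $1$.
For a lattice $L$, let $m_{i}(L)$ be the least $t$ such that $L$ contains $i$ independent vectors with $|x|^{2}\leq t$,
and put $\Pi(L)=\prod_{i}m_{i}(L)$.
The successive minima of an orthogonal sum are those of the summands taken together,
so $\Pi$ is multiplicative in orthogonal sums.

For a polarized Abelian variety $A$, the {\it period lattice\/} $L(A)$ is $H_{1}(A,\Z)$
with the real part of the Hermitian form of the polarization.
It has determinant $1$ if the polarization is principal.
For $E=\C/(\Z+\Z\tau)$ the norm is $|z|^{2}/{\rm Im}\,\tau$.
A Jacobian is polarized by its theta divisor $\Theta$, and for $x\in H_{1}(C,\R)$ one has
\begin{equation}\label{hodge}
|x|=\sup\Bigl\{\ \int_{x}\alpha \ \Bigm|\ \alpha \text{ a real harmonic $1$-form},\ \int_{C}\alpha\wedge *\alpha=1\ \Bigr\}.
\end{equation}
The precise form of the Buser-Sarnak inequality (\cite{B-S}, see also \cite{Laz}) is
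\begin{equation}\label{BS}
m_{1}(L(J(C)))\leq \frac{3}{\pi}\log (4g+3), \qquad g\geq 2.
\end{equation}

Let $(A,\theta)$ be principally polarized, over any field, and let $\Lambda$ be an integral lattice of rank $r$.
We write $A\otimes\Lambda$ for $A^{r}$ polarized by the Gram matrix of $\Lambda$.
This polarization is principal if and only if $\Lambda$ is unimodular.
Over $\C$ we have $L(A\otimes\Lambda)=L(A)\otimes\Lambda$.
If $\End(A)=\Z$, every polarization of $A^{r}$ has this form (\cite{B-L} Chapter 5),
and every Abelian subvariety of $A\otimes\Lambda$ is $A\otimes M$ for a primitive sublattice $M\subset\Lambda$.

Let $u:A\to J(C)$ be a homomorphism with $u^{*}\Theta\equiv d\theta$, $d>0$, and let $u^{\dagger}:J(C)\to A$ be its adjoint.
We denote by $f_{u}:C\to A$ the composite of an Abel-Jacobi map with $u^{\dagger}$.
The integral over $C$ of a translation-invariant $(1,1)$-form is its trace with respect to $\Theta$. Hence
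\begin{equation}\label{degree}
\deg f_{u}^{*}\theta=d\cdot\dim A .
\end{equation}
In particular, if $J(C)=E\otimes\Lambda$, a non-zero vector $v\in\Lambda$ gives a map $f_{v}:C\to E$ of degree $|v|^{2}$.
It is induced by the homomorphism $x\otimes w\mapsto (v,w)x$.

Finally we recall Castelnuovo's inequality (\cite{St} Theorem 3.11.3).
If a function field of genus $g$ is generated by two subfields of genera $g_{1},g_{2}$ and indices $n_{1},n_{2}$, then
\begin{equation}\label{Cast}
g\leq n_{1}g_{1}+n_{2}g_{2}+(n_{1}-1)(n_{2}-1).
\end{equation}

\section{The $j$-invariant}\label{sec:j}

\subsection{Two lemmas on lattices}

The first lemma will exclude the poles of $j(E)$, and the second its zeros.

\begin{lemma}\label{graph}
Let $G$ be a finite graph with oriented edges of lengths $\ell_{e}>0$.
Equip $H_{1}(G,\Z)$ with the form $(x,y)=\sum_{e}\ell_{e}x_{e}y_{e}$.
If this lattice is non-zero and unimodular, it contains a vector of norm $1$.
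\end{lemma}

\begin{proof}
Choose an edge $e$ lying on a cycle.
The integral functional $x\mapsto x_{e}$ is non-zero, so it equals $(\,\cdot\, ,u)$ for some non-zero $u\in H_{1}(G,\Z)$.
Following the direction of the flow $u$, we find a simple cycle $z$ in its support
which runs through each of its edges in the same direction as $u$.
Then $0<(z,z)\leq (z,u)=z_{e}\leq 1$, and $(z,z)$ is an integer.
\end{proof}

The next argument is the standard one for minima of tensor products (cf.\ Kitaoka \cite{Ki} Chapter 7).

\begin{lemma}\label{tensor}
Let $E_{0}$ be an elliptic curve over an algebraically closed field of any characteristic,
and let $\Lambda$ be an integral lattice with $m_{1}(\Lambda)\geq 2$.
For every non-zero homomorphism $x:E_{0}\to E_{0}\otimes\Lambda$, the pull-back of the polarization has degree at least $2$.
\end{lemma}

\begin{proof}
The ring $\End(E_{0})$ with the quadratic form $\deg$ is a lattice of rank at most $4$ and minimum $1$.
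Write $x=\sum_{i=1}^{r}\alpha_{i}\otimes v_{i}$ with the $\alpha_{i}\in\End(E_{0})$ independent and the $v_{i}\in\Lambda$ independent.
Then $r\leq 4$.
Let $S$ and $S'$ be the Gram matrices of the $\alpha_{i}$ and of the $v_{i}$.
The degree in question is
\begin{equation*}
x^{\dagger}x=\sum_{i,k}(v_{i},v_{k})\,\alpha_{i}^{\dagger}\alpha_{k}={\rm tr}(SS')\geq r\,(\det S\cdot\det S')^{1/r}.
\end{equation*}
By Hermite's inequality $m_{1}\leq (4/3)^{(r-1)/2}\det^{1/r}$, this is at least $2r(3/4)^{r-1}$,
which is at least $2$ for $r\leq 4$.
\end{proof}

\subsection{Reduction of the curve}

\begin{prop}\label{unit}
Let $E$ be any elliptic curve and let $\Lambda$ be a unimodular lattice of rank $g\geq 2$.
Suppose that $E\otimes\Lambda\simeq J(C)$ as polarized Abelian varieties.
Then $m_{1}(\Lambda)\geq 2$ and $j(E)$ is an algebraic unit.
\end{prop}

\begin{proof}
A vector of norm $1$ would split off $E$ as a polarized factor, whereas $\Theta$ is irreducible. So $m_{1}(\Lambda)\geq 2$.

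Suppose that $j=j(E)$ is not an algebraic unit.
Then $\Q(j)$ has a discrete valuation ${\rm ord}$ with ${\rm ord}(j)\neq 0$, the value $+\infty$ being allowed.
Extend it to a discrete valuation of a finitely generated field over which $C$, $E$ and the isomorphism are defined.
After completion and a finite extension, $C$ and $E$ have split semistable reduction.

First let ${\rm ord}(j)<0$.
Then $E$ is a Tate curve, and the monodromy pairing of $E\otimes\Lambda$ is the form of $\Lambda$ multiplied by $-{\rm ord}(j)$.
By the Picard-Lefschetz formula (\cite{Gr} \S 12),
the monodromy pairing of $J(C)$ is the form $\sum_{e}\ell_{e}x_{e}y_{e}$ on $H_{1}(G,\Z)$.
Here $G$ is the dual graph of the stable reduction and $\ell_{e}$ is the thickness of the node $e$.
After dividing the $\ell_{e}$ by $-{\rm ord}(j)$, Lemma \ref{graph} gives a vector of norm $1$ in $\Lambda$. This is a contradiction.

Next let ${\rm ord}(j)>0$.
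Then $E$ has good reduction, and its geometric special fibre $E_{0}$ has $j$-invariant $0$.
So the stable reduction of $C$ is of compact type, and
\begin{equation*}
E_{0}\otimes\Lambda\simeq\prod_{i}J(C_{i})
\end{equation*}
as polarized varieties, where the $C_{i}$ are its components of positive genus.
Choose $\alpha\in{\rm Aut}(E_{0})$ of order $3$, or of order $4$ if the residue characteristic is $3$.
The polarized automorphism $\alpha\otimes 1$ acts on the tangent space by a scalar $\zeta\neq\pm1$.
It permutes the irreducible components of the theta divisor up to translation, and hence permutes the factors $J(C_{i})$.
Since it preserves their tangent spaces, it preserves each factor.

Suppose that some $C_{i}$ has genus at least $2$.
By Torelli's theorem (\cite{Mi} Theorem 12.1), $\alpha\otimes 1$ restricts to $\pm s_{*}$ for an automorphism $s$ of $C_{i}$.
As $s$ acts on the regular differentials by a scalar, it acts trivially on the canonical image of $C_{i}$.
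So $s$ is the identity or the hyperelliptic involution, and $s_{*}=\pm1$. This contradicts $\zeta\neq\pm 1$.

Therefore each $J(C_{i})$ is an elliptic curve with an automorphism of the same order as $\alpha$, and so is isomorphic to $E_{0}$.
Its inclusion into $E_{0}\otimes\Lambda$ pulls the polarization back to degree $1$, contradicting Lemma \ref{tensor}.
\end{proof}

\begin{corollary}\label{conjugate}
In the situation of Proposition \ref{unit} there is $\sigma\in{\rm Aut}(\C)$ such that $E^{\sigma}\simeq\C/(\Z+\Z\tau)$ with
\begin{equation}\label{tau}
|{\rm Re}\,\tau|\leq 1/2, \qquad |\tau|\geq 1, \qquad {\rm Im}\,\tau\leq 1 .
\end{equation}
\end{corollary}

\begin{proof}
A unit has a conjugate of absolute value at most $1$.
Let $\tau$ be the corresponding point of the standard fundamental domain, and put $q=e^{2\pi i\tau}$.
If ${\rm Im}\,\tau\geq 1$, then $|q|<1/535$, so that
\begin{equation*}
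|E_{4}(\tau)|\geq 1-240\sum_{n\geq 1}n^{4}|q|^{n}>\frac12, \qquad
|\Delta(\tau)|\leq |q|\prod_{n\geq 1}(1+|q|^{n})^{24}<\frac{1}{500}.
\end{equation*}
This gives $|j(\tau)|=|E_{4}^{3}/\Delta|>62$, which is not the case.
\end{proof}

\section{The case of self-products}\label{sec:self}

\subsection{A minimal counterexample}

Assume that Theorem \ref{main1} is false.
Choose $C$ of the least possible genus $g\geq 2$ such that $J(C)\simeq E^{g}$ for some $E$ with $\End(E)=\Z$.
Then $J(C)=E\otimes\Lambda$ for a unimodular lattice $\Lambda$.
Since $J(C^{\sigma})=E^{\sigma}\otimes\Lambda$, Corollary \ref{conjugate} allows us to assume that $E=\C/(\Z+\Z\tau)$ with $\tau$ as in $(\ref{tau})$.

\begin{lemma}\label{compare}
For every non-zero sublattice $M\subset\Lambda$ we have $m_{1}(M)\leq m_{1}(L(E\otimes M))$.
\end{lemma}

\begin{proof}
For $v,w\in M$, the conditions $(\ref{tau})$ give
\begin{equation*}
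|1\otimes v+\tau\otimes w|^{2}
=\frac{|v|^{2}+2\,{\rm Re}\,\tau\cdot(v,w)+|\tau|^{2}|w|^{2}}{{\rm Im}\,\tau}
\geq |v|^{2}-|(v,w)|+|w|^{2}.
\end{equation*}
If exactly one of $v,w$ is zero, the right hand side is at least $m_{1}(M)$.
If neither is zero, it is at least $(|v|^{2}+|w|^{2})/2\geq m_{1}(M)$.
\end{proof}

Two maps $C\to E$ need not generate the function field of $C$.
The minimality of $g$ lets us apply Castelnuovo's inequality all the same.

\begin{lemma}\label{etale}
Every non-constant map from $C$ to a curve $Y$ of genus at least $2$ is \'etale.
\end{lemma}

\begin{proof}
Factor the map as $C\to Y'\to Y$ with $Y'\to Y$ \'etale of maximal degree.
Then $C\to Y'$ factors through no non-trivial \'etale cover of $Y'$,
so the pull-back $J(Y')\to J(C)$ is injective (\cite{B-L} Proposition 11.4.3).
Its image is $E\otimes M$ for some $M\subset\Lambda$.
Thus $J(Y')$ is a power of $E$, and $Y'$ has genus at least $2$.
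By minimality $Y'$ has genus $g$, so $C\to Y'$ is an isomorphism.
\end{proof}

\begin{prop}\label{genus}
If $v,w\in\Lambda$ are independent, then $g-1\leq |v|^{2}|w|^{2}$.
\end{prop}

\begin{proof}
Let $Y$ be the curve whose function field is generated by $f_{v}^{*}\C(E)$ and $f_{w}^{*}\C(E)$,
and let $k$ be the degree of $C\to Y$.
The forms $f_{v}^{*}dz$ and $f_{w}^{*}dz$ are independent and come from $Y$, so $g(Y)\geq 2$.
By $(\ref{Cast})$ we have $g(Y)-1\leq |v|^{2}|w|^{2}/k^{2}$, and by Lemma \ref{etale} we have $g-1=k(g(Y)-1)$.
\end{proof}

The inequality $(\ref{BS})$ supplies one short vector of $\Lambda$.
To find a second one, we adapt the argument used by Lazarsfeld \cite{Laz} for covers of the projective line.

\begin{prop}\label{second}
If $v\in\Lambda$ is primitive, then $m_{1}(v^{\perp})\leq \frac{4}{\pi}|v|^{2}$.
\end{prop}

\begin{proof}
Put $\mu=|v|^{2}$ and $f=f_{v}$.
Let $\Delta_{C}$ and $\Delta_{E}$ be the diagonals, and let $F_{1},F_{2}$ be fibres of the two projections of $C\times C$.
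The divisor
\begin{equation*}
\Gamma=(f\times f)^{*}\Delta_{E}-\Delta_{C}
\end{equation*}
is effective and does not contain $\Delta_{C}$.
Since $\Delta_{E}^{2}=0$, we have $\Gamma\cdot\Delta_{C}=2g-2$. Also $\Gamma\cdot F_{i}=\mu-1$.

Consider the difference map $\delta:C\times C\to J(C)$, $(x,y)\mapsto x-y$.
It contracts $\Delta_{C}$ to the origin and has finite fibres elsewhere.
It satisfies $\delta^{*}\Theta\equiv (g-1)(F_{1}+F_{2})+\Delta_{C}$ (see \cite{Laz}).
For the effective cycle $Z=\delta_{*}\Gamma$ we obtain
\begin{equation*}
\Theta\cdot Z=2\mu(g-1), \qquad {\rm mult}_{0}Z\geq \Gamma\cdot\Delta_{C}=2g-2 .
\end{equation*}
The second inequality holds because every function vanishing at $0$ pulls back to a function vanishing on $\Delta_{C}$.

As $\Lambda$ is unimodular and $v$ is primitive, the map $(v,\,\cdot\,):\Lambda\to\Z$ is surjective.
So the kernel of the homomorphism $J(C)\to E$ induced by $f$ is $P=E\otimes v^{\perp}$, and $Z$ lies in $P$.
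Put $m=m_{1}(L(P))$.
The open Euclidean ball of radius $\sqrt{m}/2$ about the origin embeds into $P$.
By Lelong's inequality, the area of $Z$ inside this ball is at least $(\pi m/4)\,{\rm mult}_{0}Z$.
The total area of $Z$ is $\Theta\cdot Z$.
Hence $m\leq 4\mu/\pi$, and Lemma \ref{compare} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $v$ be a shortest non-zero vector of $\Lambda$ and put $\mu=|v|^{2}$.
Then $\mu\geq 2$ by Proposition \ref{unit}.
Propositions \ref{genus} and \ref{second} give
\begin{equation}\label{final}
g\leq 1+\mu\,\lfloor 4\mu/\pi\rfloor .
\end{equation}
On the other hand, $\mu\leq\frac{3}{\pi}\log(4g+3)$ by Lemma \ref{compare} and $(\ref{BS})$. Therefore
\begin{equation*}
e^{\pi\mu/3}\leq 4g+3\leq \frac{16}{\pi}\mu^{2}+7 .
\end{equation*}
For $\mu=5$ the left hand side exceeds $187$ and the right hand side is less than $135$.
Each further increase of $\mu$ by $1$ multiplies the former by more than $2$ and the latter by less than $2$.
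So $\mu\leq 4$.

For $\mu=2,3,4$, the inequality $(\ref{final})$ gives $g\leq 5,\ 10,\ 21$ respectively.
But a unimodular lattice of minimum at least $2$ has rank at least $8$,
and one of minimum at least $3$ has rank at least $23$ (\cite{C-S} Chapter 16).
This contradiction proves the theorem.
\end{proof}

\subsection{Some consequences}

\begin{proof}[Proof of Corollary \ref{cor1}]
$(1)$
The polarized Abelian variety with period matrix $\tau S$ is $E\otimes\Lambda$,
where $E=\C/(\Z+\Z\tau)$ and $\Lambda$ has Gram matrix $S^{-1}$.
If it is a Jacobian, $j(E)$ is an algebraic unit by Proposition \ref{unit}.
By the theorem of Bilu, Habegger and K\"uhne \cite{B-H-K}, no singular modulus is a unit.
So $E$ has no complex multiplication, contrary to Theorem \ref{main1}.

$(2)$
Let $T=\prod_{\ell}T_{\ell}E$.
The kernel of a $k$-isogeny $E^{g}\to B$ is a finite Galois submodule of $T\otimes(\Q/\Z)^{g}$.
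By Burnside's theorem and Nakayama's lemma, the Galois group generates $\End(T_{\ell}E)$ as a $\Z_{\ell}$-algebra for each $\ell$.
Hence the kernel is $T\otimes(M/\Z^{g})$ for a group $M\subset\Q^{g}$ containing $\Z^{g}$ with finite index.
Then $B\simeq E\otimes M\simeq E^{g}$, which is not a Jacobian by Theorem \ref{main1}.
\end{proof}

\section{The case of bounded isogenies}\label{sec:isog}

In this section we deduce Theorem \ref{main2} from Theorem \ref{main3}.
We begin with a classical consequence of Castelnuovo's inequality.

\begin{lemma}\label{generated}
If the function field of a curve $Y$ is generated by functions of degree at most $R$, then $g(Y)\leq R^{2}$.
\end{lemma}

\begin{proof}
Choose such functions $x_{i}$ so that the fields $F_{i}=\C(x_{1},\dots ,x_{i})$ increase strictly from a rational function field to $\C(Y)$.
Let $g_{i}$ be the genus of $F_{i}$, and put $e_{i}=[\C(Y):F_{i}]$ and $n_{i}=e_{i}/e_{i+1}$.
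The degree of $x_{i+1}$ in $F_{i+1}$ is at most $R/e_{i+1}$, so $(\ref{Cast})$ gives
$e_{i+1}g_{i+1}\leq e_{i}g_{i}+(n_{i}-1)R$.
Now use $g_{1}=0$ and $\sum(n_{i}-1)\leq\prod n_{i}=e_{1}\leq R$.
\end{proof}

Next we pass from short periods of $A^{r}$ to small homomorphisms into $A^{r}$.
The loss does not depend on the position of $A$ in its moduli space.

\begin{lemma}\label{homs}
Let $A$ be one of the varieties $A_{j}$ of Theorem \ref{main2}, put $n=2\dim A$, and let $B$ be $A^{r}$ with any polarization $\eta$.
There exist a principally polarized $(A',\theta)$ and an isogeny $(u_{1},\dots ,u_{r}):(A')^{r}\to B$
such that $u_{i}^{*}\eta\equiv d_{i}\theta$ and
\begin{equation*}
(d_{1}\cdots d_{r})^{n}\leq (2a\sqrt{D})^{nr}\,\Pi(L(B)).
\end{equation*}
\end{lemma}

\begin{proof}
Let $x_{1},\dots ,x_{nr}$ be independent vectors of $L(B)$ with $|x_{i}|^{2}=m_{i}(L(B))$.

First let $\End(A)=\Z$, so that $B=A\otimes\Lambda$.
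By Minkowski's second theorem, the dual lattice of $L(A)$ contains independent vectors $h_{1},\dots ,h_{n}$ with $\prod|h_{k}|^{2}\leq n^{n}$.
Contraction with $h_{k}$ is a map $p_{k}:L(B)\to\Lambda$ of operator norm $|h_{k}|$.
The square matrix with rows $(p_{1}(x_{i}),\dots ,p_{n}(x_{i}))$ is invertible.
Expand its determinant along the $n$ blocks of columns.
A non-zero term gives a partition of the $x_{i}$ into sets $I_{1},\dots ,I_{n}$ of size $r$ such that each family $p_{k}(I_{k})$ is independent.
Hence
\begin{equation*}
\Pi(\Lambda)^{n}\leq\prod_{k}\prod_{x\in I_{k}}|p_{k}(x)|^{2}\leq n^{nr}\,\Pi(L(B)).
\end{equation*}
We take $A'=A$ and $u_{i}(z)=z\otimes v_{i}$, where the $v_{i}$ realize the successive minima of $\Lambda$.

Next let $A$ be an elliptic curve with complex multiplication by $\mathcal{O}\subset\C$, and take $A'=\C/\mathcal{O}$.
A period $x$ defines a homomorphism $z\mapsto zx$ from $A'$ to $B$,
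which pulls $\eta$ back to degree $|x|^{2}\sqrt{|{\rm disc}\,\mathcal{O}|}/2$.
We can select $r$ of the $x_{i}$ which are independent over $\C$, the $k$-th one having index at most $2k-1$.
For these, $(d_{1}\cdots d_{r})^{2}\leq (D/4)^{r}\,\Pi(L(B))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that $g\geq 2$.
Polarize $B=\prod A_{j}^{r_{j}}$ by the pull-back of $\Theta$.
The $A_{j}$ are simple and pairwise non-isogenous, so $L(B)$ is the orthogonal sum of the $L(A_{j}^{r_{j}})$.
Since $L(B)$ contains $N\cdot L(J(C))$, Theorem \ref{main3} gives
\begin{equation*}
\prod_{j}\Pi(L(A_{j}^{r_{j}}))=\Pi(L(B))\leq (cN^{2}\log g)^{2g}.
\end{equation*}
Apply Lemma \ref{homs} to each factor.
We obtain homomorphisms $u_{j,i}:A_{j}'\to J(C)$ with $u_{j,i}^{*}\Theta\equiv d_{j,i}\theta_{j}$, which together form an isogeny.
Repeat each $d_{j,i}$ exactly $\dim A_{j}$ times, and arrange the resulting numbers as $t_{1}\leq\cdots\leq t_{g}$. Then
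\begin{equation}\label{product}
(t_{1}\cdots t_{g})^{2}\leq (c\,a\sqrt{D}\,N^{2}\log g)^{2g}.
\end{equation}

Fix $k$ and consider those $u=u_{j,i}$ with $d_{j,i}\leq t_{k}$.
Let $Y$ be the curve whose function field is generated, inside $\C(C)$, by the function fields of the images $f_{u}(C)$.
The adjoints $u^{\dagger}$ define a surjection from $J(C)$ onto an Abelian variety of dimension at least $k$,
and this surjection factors through $J(Y)$.
So $g(Y)\geq k$.
As $3\theta_{j}$ is very ample, $(\ref{degree})$ shows that $\C(Y)$ is generated by functions of degree at most $3at_{k}$.
By Lemma \ref{generated} we get $k\leq (3at_{k})^{2}$.

Multiplying over $k$ and using $(\ref{product})$ together with $g!\geq (g/e)^{g}$, we find $g\leq cX(\log g)^{2}$.
This implies $g\leq cX(\log 2X)^{2}$.
\end{proof}

\section{Successive minima of period lattices}\label{sec:minima}

Here we prove Theorem \ref{main3}.
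As in \cite{B-P-S}, we replace the curve by a graph and use the inequality of Bollob\'as, Szemer\'edi and Thomason
(\cite{B-Sz}, see \cite{B-P-S} Section 2) :
a finite metric graph of first Betti number $k\geq 1$ and total length $\ell$ contains a simple cycle of length at most
\begin{equation}\label{girth}
c\,\frac{\log(k+1)}{k}\,\ell .
\end{equation}
The new point is to treat all thin collars together, setting the long cycles which cross them against their short cores.

\subsection{Local estimates}

Give $C$ its hyperbolic metric.
Let $T_{1},\dots ,T_{s}$ be the standard collars of the simple closed geodesics $\gamma_{1},\dots ,\gamma_{s}$ of length at most $1$,
and let $C^{\circ}$ be the closure of their complement.
By the collar theorem (\cite{Bu} Theorems 4.1.1 and 4.1.6), we have $s\leq 3g-3$, the $T_{i}$ are disjoint,
and their boundary circles have length at most $3$.
Each $T_{i}$ has half-width greater than $1$ and is conformal to $[0,w_{i}]\times\R/\Z$ with $w_{i}\geq 1$.
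The injectivity radius is at least $1/2$ on $C^{\circ}$.

Put $\varepsilon=1/20$, and choose a maximal subset $V\subset C^{\circ}$ whose points are at mutual distance at least $\varepsilon$.
Attach each point of $C^{\circ}$ to a point of $V$ by a geodesic segment of length at most $\varepsilon$.
We define a metric graph $G$ with vertex set $V$, together with a map $G\to C$, as follows.

$({\rm i})$
Two vertices at distance at most $3\varepsilon$ are joined by an edge $e$ of length $w_{e}=1$, mapped to the geodesic segment between them.

$({\rm ii})$
Each $T_{i}$ gives an edge $e$ of length $w_{e}=w_{i}$.
It is mapped to the arc $[0,w_{i}]\times\{0\}$, prolonged by the segments attached to its ends.

Comparing areas, we see that $V$ has at most $cg$ points and that each lies on at most $c$ edges of type $({\rm i})$.
So $G$ has at most $cg$ edges.
For $t\geq 1$, let $G_{t}$ be the subgraph formed by all vertices and by the edges of length at most $t$.

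\begin{lemma}\label{span}
The image of $H_{1}(G_{t},\R)$ in $H_{1}(C,\R)$ contains every class
whose intersection number with $\gamma_{i}$ vanishes for all $i$ with $w_{i}>t$.
\end{lemma}

\begin{proof}
Let $C_{t}$ be the union of $C^{\circ}$ and the $T_{i}$ with $w_{i}\leq t$.
By the exact sequence of the pair $(C,C_{t})$, the classes in question come from $H_{1}(C_{t},\R)$.
A loop in $C_{t}$ is homotopic to a chain of paths in $C^{\circ}$ and arcs $[0,w_{i}]\times\{0\}$.
Cut the paths into pieces of length at most $\varepsilon$.
The vertices attached to the two ends of a piece are equal or are joined by an edge of type $({\rm i})$.
The resulting quadrilateral has perimeter at most $6\varepsilon$, so it lies in an embedded disc.
Thus the loop is homotopic to the image of a loop in $G_{t}$.
\end{proof}

\begin{lemma}\label{norm}
$(1)$ The class of $\gamma_{i}$ satisfies $|\gamma_{i}|^{2}\leq 1/w_{i}$.

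$(2)$ There is an absolute constant $c_{0}\geq 1$ such that the class of every simple cycle $z$ of $G$ satisfies $|z|^{2}\leq c_{0}\,{\rm length}(z)$.
\end{lemma}

\begin{proof}
We use $(\ref{hodge})$.
Let $\alpha$ be a harmonic form, and write $\|\alpha\|_{U}$ for its $L^{2}$-norm on $U$, which is conformally invariant.

$(1)$
The integral of $\alpha$ over $\{x\}\times\R/\Z$ does not depend on $x$.
Averaging over $x$ and applying the Cauchy-Schwarz inequality, we get $|\int_{\gamma_{i}}\alpha|\leq w_{i}^{-1/2}\|\alpha\|_{T_{i}}$.

$(2)$
For an edge $e$ of type $({\rm i})$, let $U_{e}$ be the ball of radius $1/2$ about one of its ends.
For an edge of type $({\rm ii})$, let $U_{e}$ be the $1/2$-neighbourhood of $T_{i}$.
We claim that
\begin{equation}\label{edge}
\Bigl|\int_{e}\alpha\,\Bigr|\leq c\sqrt{w_{e}}\,\|\alpha\|_{U_{e}} .
\end{equation}
If $p\in C^{\circ}$, the mean value inequality bounds $\alpha$ pointwise on $B(p,1/4)$ by $c\|\alpha\|_{B(p,1/2)}$.
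This proves $(\ref{edge})$ for type $({\rm i})$.
For type $({\rm ii})$, it bounds the integrals over the two attached segments, and over any arc of $\partial T_{i}$, by $c\|\alpha\|_{U_{e}}$.
Since $\alpha$ is closed, we may then replace the integral over $[0,w_{i}]\times\{0\}$
by the average over $y$ of the integrals over $[0,w_{i}]\times\{y\}$.
This average is at most $\sqrt{w_{i}}\,\|\alpha\|_{T_{i}}$ in absolute value, and $(\ref{edge})$ follows.

A point $p\in C$ lies in at most $c$ of the sets $U_{e}$.
Indeed $B(p,1)$ has bounded area, so it contains boundedly many vertices.
Moreover each of the disjoint collars at distance at most $1/2$ from $p$ meets $B(p,1)$ in a set whose area is bounded below.
Summing $(\ref{edge})$ over the edges of $z$ and using the Cauchy-Schwarz inequality, we obtain $(2)$.
\end{proof}

\subsection{Global estimate}

\begin{proof}[Proof of Theorem \ref{main3}]
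Let $n(t)$ be the number of $i$ with $m_{i}\leq t$.
Let $\ell(t)$ be the total length of $G_{t}$, and put $K=c_{0}\log(2g+1)$.
We first show that
\begin{equation}\label{count}
2g-n(Kt)-n(1/t)\leq c\,\ell(t)/t \qquad \text{for all } t\geq 1 .
\end{equation}

By Lemma \ref{norm} $(1)$, the $\gamma_{i}$ with $w_{i}>t$ span a space of dimension at most $n(1/t)$.
By Lemma \ref{span}, the image of $H_{1}(G_{t},\R)$ in $H_{1}(C,\R)$ therefore has dimension at least $2g-n(1/t)$.
Let $F$ be the span of the periods $x$ with $|x|^{2}\leq Kt$,
and let $k$ be the rank of the map $H_{1}(G_{t},\R)\to H_{1}(C,\R)/F$.
Then $k$ is at least the left hand side of $(\ref{count})$, and we may assume that $k\geq 1$.

To a spanning forest of $G_{t}$, add $k$ edges whose fundamental cycles are independent modulo $F$.
The subgraph so obtained has first Betti number $k$, and its homology injects into $H_{1}(C,\R)/F$.
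Hence each of its simple cycles $z$ satisfies $|z|^{2}>Kt$,
and so has length greater than $t\log(2g+1)$ by Lemma \ref{norm} $(2)$.
Since $k\leq 2g$, comparison with $(\ref{girth})$ gives $k\leq c\,\ell(t)/t$. This proves $(\ref{count})$.

Now integrate $(\ref{count})$ against $dt/t$ over $[1,\infty)$.
An edge $e$ contributes $w_{e}\int_{w_{e}}^{\infty}t^{-2}dt=1$ to $\int\ell(t)\,t^{-2}dt$, and there are at most $cg$ edges.
With $\log^{+}=\max(\log,0)$ we obtain
\begin{equation*}
\sum_{i}\log^{+}\frac{m_{i}}{K}-\sum_{i}\log^{+}\frac{1}{m_{i}}\leq cg .
\end{equation*}
As $K\geq 1$, we have $\log m\leq\log K+\log^{+}(m/K)-\log^{+}(1/m)$ for every $m>0$.
Therefore $\sum_{i}\log m_{i}\leq 2g\log K+cg$, which is the assertion.
\end{proof}

\end{document}
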